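# The square root of the inverse different in weakly ramified extensions: proof of the conjectures of Vinatier and of Bley, Burns and Hahn

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the square root of the inverse different is a free $\mathbb Z[G]$-module in every weakly ramified Galois extension of number fields of odd degree with group $G$. This is Vinatier's conjecture. We also prove its refinement in relative $K$-theory, conjectured by Bley, Burns and Hahn. In arbitrary degree, we extend Taylor's theorem on rings of integers to all weakly ramified extensions, and we determine the class of the square root of the inverse different whenever it exists.

## 1. Introduction

Let $N/F$ be a finite Galois extension of number fields with group $G$. It is *weakly ramified* if all second ramification groups $G_2(\mathfrak P)$ are trivial. Let $\mathcal A_{N/F}$ be the fractional ideal whose square is the inverse different, if there is one. It always exists when $|G|$ is odd. In a weakly ramified extension it is locally free, so it has a class $[\mathcal A_{N/F}]\in\mathrm{Cl}(\mathbb Z[G])$.

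### Previous results

Suppose that $N/F$ is weakly ramified of odd degree. Vinatier's conjecture asserts that $\mathcal A_{N/F}$ is free over $\mathbb Z[G]$ (see [V2] for $F=\mathbb Q$, and [ABCK, Conjecture 1.2] in general).

* Erez [E] proved it for tame extensions.
* Vinatier [V1] proved it when $F=\mathbb Q$ and the decomposition groups at wild places are abelian. He also bounded the order of the class for $p$-extensions of $\mathbb Q$ [V2].
* Pickett and Vinatier [PV] proved it under three hypotheses at each wild place: the decomposition group is abelian, the inertia group is cyclic, and the completion of $F$ is absolutely unramified.
* Bley, Burns and Hahn conjectured a finer equality $\mathfrak a_{N/F}=\mathfrak c_{N/F}$ in $K_0(\mathbb Z[G],\mathbb Q[G])$ [BBH, Conjecture 10.7]. They proved it under the same three hypotheses and checked further cases by computer.
* Kuang [Ku1] bounded the orders of $\mathfrak a_{N/F}$ and $\mathfrak c_{N/F}$ for $p$-extensions with $p$ unramified in $F$.

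For tame extensions of any degree, Taylor [T1] proved that $[O_N]$ equals the root number class $W_{N/F}$. Agboola, Burns, Caputo and Kuang [ABCK, Theorem 1.5] determined $[\mathcal A_{N/F}]$ for tame extensions, following Caputo and Vinatier [CV]. Kuang [Ku2] treated some wild extensions of even degree, again under the three hypotheses of [PV].

### New results

We remove all three hypotheses.

**Theorem A.** *If $N/F$ is weakly ramified of odd degree, then $\mathcal A_{N/F}$ is a free $\mathbb Z[G]$-module.*

**Theorem B.** *If $N/F$ is weakly ramified of odd degree, then $\mathfrak a_{N/F}=\mathfrak c_{N/F}$.*

The definitions of these two elements are recalled in §8. To treat arbitrary degree, put
$$\mathcal B_{N/F}=\prod_{\mathfrak P}\mathfrak P^{\,1-|G_1(\mathfrak P)|}.$$
This ideal is $O_N$ when $N/F$ is tame, and it is locally free whenever $N/F$ is weakly ramified.

**Theorem C.** *Let $N/F$ be any weakly ramified Galois extension. Wild ramification above $2$ is allowed.*

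1. *We have $[\mathcal B_{N/F}]=W_{N/F}$.*
2. *If $\mathcal A_{N/F}$ exists, then $[\mathcal A_{N/F}]=W_{N/F}+\langle j\rangle$. Here $\langle j\rangle$ is the class, defined in §§7–8, given by the signs of certain tame Galois–Jacobi sums at the irreducible symplectic characters of $G$. In particular $2[\mathcal A_{N/F}]=0$.*

All three theorems follow from Theorem 3.2, which compares norm resolvents with Galois Gauss sums in an arbitrary weakly ramified local extension. The main new ingredient is an explicit resolvent, built in §4 from a power series in several variables. It treats all characters of the wild inertia group simultaneously, and its denominators do not grow under multiplication.

The idea of obtaining generators from Dwork-type exponentials is due to Pickett [P]; see also [PV] and [PT]. Our power series is constructed by the method of Lubin and Tate [LT], in coordinates suggested by Raynaud's equations for vector space schemes [R]. Enlarging an extension by an unramified one so that it splits is used in [PV] and [J]. The global framework and the use of induction are those of Fröhlich and Taylor.

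## 2. Standard tools

Write $\Omega_E$ for the absolute Galois group of $E$. Let $\mathbb Q^c\subset\mathbb C$, and fix an embedding $\mathbb Q^c\to\mathbb Q_\ell^c$ for each prime $\ell$. Let $\mathcal I_\ell\subset\Omega_{\mathbb Q_\ell}$ be the inertia group. Let $O_\ell^{ur}\subset O_\ell^t$ be the valuation rings of the maximal unramified extension $\mathbb Q_\ell^{ur}$ and the maximal tame extension $\mathbb Q_\ell^t$.

### 2.1. Determinants

Let $R_G$ be the ring of virtual characters of a finite group $G$. Put $\deg\chi=\chi(1)$ and $(\psi_2\chi)(g)=\chi(g^2)$. We consider homomorphisms $f$ from $R_G$ to $\mathbb Q^{c\times}$ or $\mathbb Q_\ell^{c\times}$, with Galois action $({}^\omega f)(\chi)=\omega(f(\omega^{-1}\chi))$.

An invertible matrix $x$ over the group algebra defines such a homomorphism $\operatorname{Det}(x)$, by taking its determinant in each representation. We have ${}^\omega\operatorname{Det}(x)=\operatorname{Det}(\omega x)$, where $\omega$ acts on coefficients. Write
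$$f\sim_\ell f'\quad\text{if}\quad f/f'\in\operatorname{Det}(O_\ell^t[G]^\times).$$
We use the following results; see [F, Chapter II] and [T2].

**(D1)** The determinant of an invertible matrix over $O_\ell^t[G]$ is $\sim_\ell1$. Hence so is $V\mapsto\det(\alpha\mid\operatorname{Hom}_G(Y,V))$, for any automorphism $\alpha$ of a finitely generated projective module $Y$. The relation $\sim_\ell$ is preserved by composition with induction, restriction and inflation of characters. It is also preserved by composition with multiplication by the character of a $\mathbb Q_\ell^t$-representation.

**(D2)** (Taylor's fixed point theorem [T1, Theorem 6].) If $f\sim_\ell1$ and $f$ is fixed by $\Omega_E$, where $\mathbb Q_\ell\subseteq E\subseteq\mathbb Q_\ell^t$, then $f\in\operatorname{Det}(O_E[G]^\times)$.

**(D3)** (Cassou-Noguès and Taylor [CT]; [T2, Chapter 9].) The group $\operatorname{Det}(O_\ell^{ur}[G]^\times)$ is stable under $f\mapsto f\circ\psi_2$. So by (D2), if $f\sim_\ell1$ and $f$ is fixed by $\mathcal I_\ell$, then $f\circ\psi_2\sim_\ell1$.

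**Lemma 2.1.** *If $f\circ\operatorname{Ind}_H^G\sim_\ell1$ for every nilpotent subgroup $H$ of $G$, then $f\sim_\ell1$.*

*Proof.* Let $E=\mathbb Q_\ell^t$ and $\Gamma=\operatorname{Gal}(E(\mu_{|G|})/E)$. The Witt–Berman theorem [S2, §12.6] gives $1=\sum_H\operatorname{Ind}_H^G\lambda_H$. Here each $\lambda_H$ is a virtual $E$-representation, and each $H$ is a semidirect product of a cyclic group by a group of coprime prime-power order acting through $\Gamma$.

The group $\Gamma$ is an $\ell$-group, and it fixes all roots of unity of order prime to $\ell$. So each of these actions is trivial, and each $H$ is nilpotent. Now apply (D1) to $f(\chi)=\prod_Hf(\operatorname{Ind}_H^G(\lambda_H\cdot\chi|_H))$. ∎

### 2.2. Galois Gauss sums

Until §8, $L/K$ is a Galois extension of finite extensions of $\mathbb Q_p$. Its group is $G$, its inertia group is $I$, and $\phi\in G$ is a lift of Frobenius. The residue field $k_K$ has $q=q_K$ elements, $\pi$ is a uniformiser of $K$, and $\mathfrak D_K$ is the different of $K/\mathbb Q_p$.

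The reciprocity map $\operatorname{rec}$ sends uniformisers to arithmetic Frobenius elements. We use it to view linear characters as characters of $K^\times$. Let $\mathbf e_K=\mathbf e_{\mathbb Q_p}\circ\operatorname{Tr}_{K/\mathbb Q_p}$, where $\mathbf e_{\mathbb Q_p}(p^{-n})=\exp(2\pi i/p^n)$ is the standard additive character.

The Galois Gauss sum $\tau=\tau_K:R_G\to\mathbb Q^{c\times}$ is invariant under inflation and has the following properties ([M]; [F, Chapters I and III]).

**(G1)** If $\chi$ is unramified, then $\tau(\chi)=\det_\chi(\mathfrak D_K)^{-1}$. If $\chi$ is linear of conductor $\pi^n$ with $n\ge1$, and $c$ generates $\pi^n\mathfrak D_K$, then
$$\tau(\chi)=\sum_{x\in(O_K/\pi^n)^\times}\chi(x/c)\,\mathbf e_K(x/c).$$

**(G2)** For $M=L^H$ and $\chi\in R_H$, we have $\tau_K(\operatorname{Ind}\chi)=\tau_M(\chi)\,\tau_K(\operatorname{Ind}1)^{\chi(1)}$.

**(G3)** We have $\tau(\chi)\tau(\bar\chi)=\det_\chi(-1)\,q^{a(\chi)}$, where $a(\chi)$ is the exponent of the Artin conductor.

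**(G4)** For $\omega\in\Omega_{\mathbb Q}$ we have $({}^\omega\tau)(\chi)=\tau(\chi)\det_\chi(\epsilon_p(\omega))^{-1}$, where $\epsilon_p$ is the $p$-adic cyclotomic character.

For a representation $V$ with character $\chi$, put
$$y(\chi)=\det(-\phi\mid V^I),\qquad \operatorname{sw}(\chi)=a(\chi)-\dim(V/V^I),$$
and define
$$\tau'=\tau\,y^{-1},\qquad\tau^\sharp=\tau\,y^{-2}\,q^{-\operatorname{sw}}.$$
The functions $y$ and $q^{\operatorname{sw}}$ are fixed by $\Omega_{\mathbb Q}$ and invariant under inflation. Since $y(\chi)$ is the leading coefficient of the Euler polynomial $\det(1-\phi X\mid V^I)$, we have $y_K\circ\operatorname{Ind}=y_M$.

### 2.3. Norm resolvents

For $x\in L$ put $r_G(x)=\sum_{g\in G}g(x)g^{-1}$. Then $r_G(\lambda x)=\lambda\,r_G(x)$ for $\lambda\in K[G]$, and $\omega r_G(x)=r_G(x)\cdot\omega|_L$ for $\omega\in\Omega_K$. If a fractional ideal $\mathcal X$ of $L$ equals $O_K[G]x$, its *norm resolvent* is
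$$\mathcal N(\mathcal X)=\mathcal N_{L/K}(\mathcal X)=\prod_{\sigma}\operatorname{Det}(\sigma r_G(x)),$$
where $\sigma$ runs over representatives of $\Omega_{\mathbb Q_p}/\Omega_K$.

There is an intrinsic description. Let $\Sigma$ be the set of $\mathbb Q_p$-embeddings $L\to\mathbb Q_p^c$, and consider the $\mathbb Q_p^c[G]$-isomorphism
$$\mathbb Q_p^c\otimes_{\mathbb Z_p}\mathcal X\longrightarrow\operatorname{Map}(\Sigma,\mathbb Q_p^c),\qquad 1\otimes x\mapsto(\sigma\mapsto\sigma x).\tag{2.1}$$
Its determinant with respect to $\mathbb Z_p[G]$-bases of $\mathcal X$ and $\operatorname{Map}(\Sigma,\mathbb Z_p)$ is well defined modulo $\operatorname{Det}(\mathbb Z_p[G]^\times)$. If $(\alpha_i)$ is a $\mathbb Z_p$-basis of $O_K$, the matrix in the basis $(\alpha_ix)$ is $(\sigma(\alpha_i)\,\sigma r_G(x))_{i,\sigma}$. So this determinant is
$$\delta_K^{\deg}\,\mathcal N(\mathcal X),\qquad\text{where }\delta_K=\det(\sigma\alpha_i).$$
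In particular, $\mathcal N(\mathcal X)$ is independent of all choices modulo $\operatorname{Det}(\mathbb Z_p[G]^\times)$. We record four formal properties.

**(R1)** *The function $\mathcal N(\mathcal X)/\tau$ is fixed by $\mathcal I_p$.* Indeed, $\omega\in\mathcal I_p$ multiplies $\mathcal N(\mathcal X)(\chi)$ by the value of $\det_\chi$ at the transfer of $\omega$ to $\Omega_K^{ab}$. That transfer is $\operatorname{rec}(\epsilon_p(\omega)^{-1})$, so the claim follows from (G4).

**(R2)** *If $\Delta\subseteq G$ is normal, then $\mathcal N_{L/K}(\mathcal X)\circ\operatorname{Inf}\sim_p\mathcal N_{L^\Delta/K}(\mathcal X^\Delta)$.* Indeed, $\mathcal X^\Delta$ is generated by the trace of $x$.

**(R3)** *Let $M=L^H$ and $\mathcal X=\alpha\mathcal Y$, with $\alpha\in M^\times$ and $\mathcal Y$ free over $O_M[H]$. Put $\delta_{M/K}=\delta_M\delta_K^{-[M:K]}$. Then*
$$\mathcal N_{L/K}(\mathcal X)\circ\operatorname{Ind}_H^G\ \sim_p\ \bigl(N_{M/\mathbb Q_p}(\alpha)\,\delta_{M/K}\bigr)^{\deg}\,\mathcal N_{L/M}(\mathcal Y).$$
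This follows by viewing (2.1) as a map of $H$-modules. By the tower formula for discriminants, $\delta_{M/K}^2\in q_M^{d_{M/K}}\mathbb Z_p^\times$, where $d_{M/K}$ is the exponent of the different of $M/K$.

**(R4)** *Suppose $G=I\rtimes\langle\phi\rangle$, and put $K'=L^I$. Suppose $\mathcal X=O_{K'}[I]x_0$ with $\phi x_0=x_0$. Then*
$$\mathcal N(\mathcal X)\equiv\prod_\sigma\operatorname{Det}(\sigma r_I(x_0))\pmod{\operatorname{Det}(O_p^{ur}[G]^\times)}.$$
To see this, let $\beta$ generate a normal integral basis of $K'/K$. Then $\beta x_0$ generates $\mathcal X$ over $O_K[G]$, and $r_G(\beta x_0)=r_{\langle\phi\rangle}(\beta)\,r_I(x_0)$. The first factor is a unit of $O_{K'}[G]$, because $K'/K$ is unramified.

Finally, we quote Taylor's two local theorems ([T1]; [F, Theorems 30 and 31]). They are usually stated for a function $\tau^*$, which differs from $\tau'$ by an element of $\operatorname{Det}(G)$.

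**(T)** *If $L/K$ is tame, then $\mathcal N(O_L)\sim_p\tau'$, and $\tau'\sim_\ell1$ for all $\ell\ne p$.*

## 3. The local theorem

From now on $L/K$ is weakly ramified. Put $P=G_1$, and write $I=P\rtimes C$ with $C$ cyclic of order $e$ prime to $p$. By [S1, IV §2, Proposition 9], $P$ embeds in the additive group of the residue field, and $C$ acts on it through a faithful multiplicative character. Hence
$$C\text{ acts freely on }P\smallsetminus\{1\}\text{ and on the nontrivial characters of }P.\tag{3.1}$$
The complements of $P$ in $I$ are conjugate, so $G=P\,N_G(C)$.

By Köck's theorem ([Kö, Theorem 1.1]; see also [J]), $\mathfrak P_L^n$ is free over $O_K[G]$ whenever $n\equiv1\pmod{|P|}$. This applies to
$$\mathcal B=\mathcal B_{L/K}=\mathfrak P_L^{1-|P|}\qquad\text{and}\qquad\mathcal A=\mathcal A_{L/K}=\mathfrak P_L^{1-|P|(e+1)/2}.$$
The different has exponent $|I|+|P|-2$, so $\mathcal A$ exists exactly when $e$ is odd.

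Choose $\phi\in N_G(C)$. For a representation $V$, let $V'$ be the $G$-stable complement of $V^P$, and put
$$z(V)=\det(-\phi\mid(V')^C).$$
By (3.1), $\dim(V')^C=\frac1e\dim V'=\operatorname{sw}(V)$.

**Lemma 3.1.**

1. *We have $yz\sim_p1$.*
2. *For $\ell\neq p$, we have $z\sim_\ell1$ and $q^{\operatorname{sw}}\sim_\ell1$.*
3. *The functions $y$, $z$ and $q^{\operatorname{sw}}$ are fixed by $\Omega_{\mathbb Q}$ and are positive on symplectic representations.*

*Proof.* (1) We have $V^I\oplus(V')^C=V^C=\operatorname{Hom}_G(\mathbb Z_p[G/C],V)$. The module $\mathbb Z_p[G/C]$ is projective, and $-\phi$ acts on it by right multiplication. Apply (D1).

(2) Let $\varepsilon=|P|^{-1}\sum_{g\in P}g$. The module $(1-\varepsilon)\mathbb Z_\ell[I/C]$ has the basis $gC-C$ for $g\in P\smallsetminus\{1\}$, and $C$ permutes this basis freely. Since $[I:C]$ is prime to $\ell$, the module is projective over $\mathbb Z_\ell[I]$. Thus $Y=(1-\varepsilon)\mathbb Z_\ell[G/C]$ is projective, and $\operatorname{Hom}_G(Y,V)=(V')^C$. Apply (D1) to the automorphisms $-\phi$ and $q$ of $Y$.

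(3) The Galois invariance is clear. If $V$ is symplectic, then $V^I$ and $(V')^C$ are nondegenerate subspaces on which $-\phi$ preserves the form. So $y(V)=z(V)=1$. ∎

**Theorem 3.2.** *For every prime $p$ and every weakly ramified Galois extension $L/K$ of $p$-adic fields,*
$$\mathcal N(\mathcal B)\sim_p\tau^\sharp,\qquad\text{and}\qquad\tau'\sim_\ell1\ \text{ for all }\ell\ne p.$$

For tame extensions this is (T), since then $\operatorname{sw}=0$, $z=1$ and $y\sim_p1$. We prove the case $I=P$ in §§4–5 and deduce the general case in §6.

## 4. An explicit resolvent

Fix a finite field $k$ with $Q=p^d$ elements. Write $[u]$ for the Teichmüller lift of $u\in k$, and $\operatorname{tr}=\operatorname{Tr}_{k/\mathbb F_p}$. Normalise the valuation on $\mathbb Q_p^c$ by $\operatorname{ord}p=1$, and let $\mathfrak m=\{x:\operatorname{ord}x>0\}$.

Put $\xi=\mathbf e_{\mathbb Q_p}(p^{-2})$ and $\zeta=\xi^p$. Let $\gamma\in\mathbb Q_p(\zeta)$ be Dwork's uniformiser, so that
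$$\gamma^{p-1}=-p,\qquad\zeta\equiv1+\gamma\pmod{\gamma^2}.$$

Let $T=(T_j)_{j\in\mathbb Z/d}$ be variables, and set
$$\Lambda(T)=(pT_j+T_{j-1}^p)_j,\qquad u*T=([u]^{p^j}T_j)_j\quad(u\in k).$$
Then $\Lambda(u*T)=u*\Lambda(T)$.

**Lemma 4.1.** *There is a series $\mathcal E=1+\sum_jT_j+(\text{terms of degree}\ge2)$ in $\mathbb Z_p[[T]]$ with $\mathcal E(\Lambda(T))=\mathcal E(T)^p$. If $u\in\mathbb F_{p^m}\subseteq k$, then*
$$\prod_{i=0}^{m-1}\mathcal E(u^{p^i}*T)=\mathcal E(T)^{n},\qquad\text{where }n=\sum_{i=0}^{m-1}[u]^{p^i}\in\mathbb Z_p.\tag{4.1}$$

*Proof.* Start with $\mathcal E_1=1+\sum T_j$. Suppose $\mathcal E_s\in\mathbb Z_p[T]$ is invariant under the cyclic shift of the variables and satisfies the functional equation in degrees at most $s$. Shift invariance gives $\mathcal E_s\circ\Lambda\equiv\mathcal E_s^p\pmod p$. So the part $D$ of degree $s+1$ of $\mathcal E_s\circ\Lambda-\mathcal E_s^p$ is divisible by $p$. It is also shift invariant. Then $\mathcal E_{s+1}=\mathcal E_s+D/(p-p^{s+1})$ has the same properties up to degree $s+1$. Let $\mathcal E$ be the limit.

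The quotient $U$ of the two sides of (4.1) satisfies $U\circ\Lambda=U^p$. It has constant term $1$ and no linear term. If $h$ were the lowest nonzero homogeneous part of $U-1$, of degree $s\ge2$, we would get $p^sh=ph$. Hence $U=1$. ∎

Call $\theta\in\mathbb Q_p^c$ *admissible* if $-1/Q\le\operatorname{ord}\theta<0$. Then $p\theta^i\in\mathfrak m$ for $0\le i<Q$, so
$$(\theta+X)^{p^j}\equiv\theta^{p^j}+X^{p^j}\pmod{\mathfrak m[X]}\qquad(0\le j\le d).\tag{4.2}$$
By Hensel's lemma, the roots of $X-X^Q=\theta-\theta^Q$ are elements
$$\theta_w\equiv\theta+[w]\pmod{\mathfrak m}\qquad(w\in k)$$
of $\mathbb Q_p(\mu_{Q-1},\theta)$.

Define $t(\theta)=(t_0,\dots,t_{d-1})$ by $t_j=\gamma\theta^{p^j}$. Then $\operatorname{ord}t_j\ge\frac1{p-1}-\frac1p>0$, and
$$t_j^p=-p\,t_{j+1}\quad(j<d-1),\qquad t_{d-1}^p=-p\theta^{Q-1}\,t_0.\tag{4.3}$$
In particular,
$$\Lambda(t(\theta))=\bigl(p\gamma(\theta-\theta^Q),0,\dots,0\bigr).\tag{4.4}$$

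Let $P=\{g_w:w\in k\}$ be a multiplicative copy of the additive group of $k$; in §5 it will be the wild inertia group. Its characters are $\chi_u(g_w)=\zeta^{\operatorname{tr}(uw)}$ for $u\in k$. Define
$$\rho_\theta(u)=\mathcal E(u*t(\theta)),\qquad b(\theta)=\frac1Q\sum_{u\in k}\rho_\theta(u),\qquad r_\theta=\sum_{w\in k}b(\theta_w)\,g_w^{-1}.$$

**Proposition 4.2.** *Let $\theta$ be admissible.*

1. *We have $\sigma b(\theta)=b(\sigma\theta)$ for all $\sigma\in\Omega_{\mathbb Q_p}$. Hence $b(\theta)\in\mathbb Q_p(\theta)$, and $\sigma r_\theta=r_{\sigma\theta}$ for $\sigma\in\mathcal I_p$.*
2. *We have $\chi_u(r_\theta)=\rho_\theta(u)$ for all $u\in k$.*
3. *Let $\theta^{(1)},\dots,\theta^{(n)}$ have the same valuation as $\theta$. Then every coefficient of $\prod_ir_{\theta^{(i)}}$, and every coefficient of its inverse, has valuation at least $(Q-1)\operatorname{ord}\theta>-1$.*

*Proof.* For a nonconstant monomial $T^{\mathbf a}=\prod_{j=0}^{d-1} T_j^{a_j}$, the sum $\sum_u(u*T)^{\mathbf a}$ equals $(Q-1)T^{\mathbf a}$ if
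$$\sum_ja_jp^j\equiv0\pmod{Q-1},\tag{4.5}$$
and it is zero otherwise.

(1) Condition (4.5) implies that $p-1$ divides $\sum a_j$, so $\gamma^{\sum a_j}\in\mathbb Q_p$. Thus $b(\theta)$ is the value at $\theta$ of a fixed series with coefficients in $\mathbb Q_p$. For the last assertion, note that $\sigma(\theta_w)=(\sigma\theta)_w$ when $\sigma\in\mathcal I_p$.

(2) We first show that
$$\rho_{\theta_w}(u)=\zeta^{\operatorname{tr}(uw)}\rho_\theta(u).\tag{4.6}$$
By (4.4) and the functional equation, $\rho_\theta(u)^p$ depends only on $u$ and $\theta-\theta^Q$. So $\rho_{\theta_w}(u)/\rho_\theta(u)$ is a $p$-th root of unity.

By (4.2), $t_j(\theta_w)-t_j(\theta)\equiv\gamma[w]^{p^j}\pmod{\gamma\mathfrak m}$. All coordinates lie in $\mathfrak m$, so the terms of $\mathcal E$ of degree at least $2$ contribute an element of $\gamma\mathfrak m$ to $\rho_{\theta_w}(u)-\rho_\theta(u)$. Therefore
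$$\rho_{\theta_w}(u)/\rho_\theta(u)\equiv1+\gamma\sum_j[uw]^{p^j}\equiv\zeta^{\operatorname{tr}(uw)}\pmod{\gamma\mathfrak m}.$$
The $p$-th roots of unity are distinct modulo $\gamma\mathfrak m$, which proves (4.6). It follows that $b(\theta_w)=Q^{-1}\sum_u\chi_u(g_w)\rho_\theta(u)$, and (2) is Fourier inversion.

(3) Put $t=t(\theta)$. We claim that every series $\Phi(T)$ with integral coefficients in a finite extension of $\mathbb Q_p$ satisfies
$$\operatorname{ord}\Bigl(\frac1Q\sum_u\Phi(u*t)\Bigr)\ge(Q-1)\operatorname{ord}\theta.\tag{4.7}$$
It suffices to treat a nonconstant monomial satisfying (4.5). By (4.3), we may replace $t_j^p$ by an integral multiple of $t_{j+1}$, with indices taken modulo $d$. This lowers $\sum a_j$, keeps $\mathbf a\ne0$, and preserves (4.5). Eventually all $a_j$ are at most $p-1$, and then (4.5) forces all of them to equal $p-1$. So $t^{\mathbf a}$ is an integral multiple of $\prod_jt_j^{p-1}=(-1)^dQ\,\theta^{Q-1}$. This proves (4.7).

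By (2) and (4.6), the coefficient of $g_w^{-1}$ in $(\prod_ir_{\theta^{(i)}})^{\pm1}$ is
$$\frac1Q\sum_u\frac{\rho_{\theta_w}(u)}{\rho_\theta(u)}\prod_i\rho_{\theta^{(i)}}(u)^{\pm1}.$$
The coordinates of $t(\theta_w)$ and $t(\theta^{(i)})$ are unit multiples of those of $t$, and $\mathcal E$ is a unit of $\mathbb Z_p[[T]]$. So the summand has the form $\Phi(u*t)$, and (4.7) applies. ∎

**Lemma 4.3.** *There are $\pi\in p(1+p\mathbb Z_p)$ and a root $\theta$ of $X-X^Q=1/\pi$ such that $\rho_\theta(1)=\xi$.*

*Proof.* Let $h(X)=\mathcal E(X,0,\dots,0)=1+X+\cdots$. There is a unique $x\in\gamma\mathbb Z_p[\zeta]$ with $h(x)=\zeta$, and $x\equiv\gamma\pmod{\gamma^2}$. For $a\in\mathbb F_p^\times$, (4.1) gives $h([a]x)=\zeta^a$. So the automorphism $\zeta\mapsto\zeta^a$ multiplies $x$ by $[a]$. It also multiplies $\gamma$ by $[a]$. Hence $x/\gamma\in1+p\mathbb Z_p$.

Put $\pi=p\gamma/x$. By (4.4), any root $\theta$ satisfies $\rho_\theta(1)^p=h(x)=\zeta$. By (4.6), replacing $\theta$ with a suitable $\theta_w$ gives $\rho_\theta(1)=\xi$. ∎

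## 5. Proof of Theorem 3.2 when $I=P$

### 5.1. Reduction to standard extensions

Let $K'/K$ be a finite unramified extension, with residue field $k$ of order $Q$. Let $\pi$ be a uniformiser of $K$, and let $\theta-\theta^Q=1/\pi$. Then $\operatorname{ord}\theta=-\operatorname{ord}(\pi)/Q$. So $\theta$ is admissible, and $K(\theta)/K$ is totally ramified of degree $Q$, with uniformiser $1/\theta$.

We call $L=K'(\theta)$ a *standard extension* of $K$. It contains all the $\theta_w$, so it is Galois over $K$, with group
$$G=P\rtimes\langle\phi\rangle,\qquad g_w\theta=\theta_w,\quad\phi\theta=\theta,\quad\phi g_w\phi^{-1}=g_{w^q},$$
where $P=\operatorname{Gal}(L/K')$. For $w\ne0$, the element $1/\theta_w-1/\theta$ generates $\mathfrak P_L^2$. Thus $G_0=G_1=P$ and $G_2=1$.

**Lemma 5.1.** *The reciprocity map of $L/K'$ sends $\pi$ to $1$, and sends $1+\pi x$ to $g_{-\bar x}$ for $x\in O_{K'}$. Its kernel is $\pi^{\mathbb Z}\mu_{Q-1}(1+\pi^2O_{K'})$.*

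*Proof.* The norm of $-\theta$ is $1/\pi$, which gives the first assertion.

Put $\pi'=\pi/(1+\pi x)$, and let $\theta'-\theta'^Q=1/\pi'=1/\pi+x$. By (4.2), $\theta'=\theta+\beta$ with $\beta$ integral and $\beta-\beta^Q\equiv x\pmod{\mathfrak m}$. The extension $K'(\theta')/K'$ is also abelian, and $\pi'$ is a norm from it. So $s=\operatorname{rec}_{K'}(\pi')$ fixes $\theta'$, and $s\beta\equiv\beta^Q$. Hence
$$s\theta=\theta+\beta-s\beta\equiv\theta+x.$$
Thus $\pi'$ maps to $g_{\bar x}$, which gives the second assertion. The description of the kernel follows. ∎

Now let $L_1/K$ be any weakly ramified Galois extension whose inertia group is a $p$-group. Let $K_1$ be its inertia field, and let $K'/K_1$ be unramified of degree $p$. The extension $L_1/K_1$ is elementary abelian, with conductor dividing $\pi^2$. The norm from $K'$ to $K_1$ maps the kernel in Lemma 5.1 into $K_1^{\times p}(1+\pi^2O_{K_1})$, and so into the norm group of $L_1/K_1$. By class field theory $L_1\subseteq K'(\theta)$, for *every* choice of $\pi$ and $\theta$.

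In both fields, $\mathcal B=\{x:\operatorname{ord}x>-\operatorname{ord}\pi\}$. By (R2) and invariance under inflation, it suffices to prove Theorem 3.2 for $L=K'(\theta)$. **If $K/\mathbb Q_p$ is unramified, we choose $\pi$ and $\theta$ as in Lemma 4.3.**

### 5.2. The Gauss sums

For $u\in k$, put $K_u=K([u])$, with residue field $k_u$. The stabiliser of $\chi_u$ in $G$ is $G_u=\operatorname{Gal}(L/K_u)$. By [S2, §8.2], every irreducible character of $G$ has the form
$$\chi=\operatorname{Ind}_{G_u}^G\lambda,$$
where $\lambda$ is a linear character extending $\chi_u$. The restriction $\chi|_P$ is the sum of the $\chi_{u'}$, where $u'$ runs over the orbit of $u$ under $u\mapsto u^q$.

Define a homomorphism $\eta$ on $R_G$ by giving its value on each such $\chi$:
$$\eta(\chi)=\begin{cases}1&\text{if $K/\mathbb Q_p$ is ramified},\\[2pt] \xi^{\operatorname{Tr}_{K_u/\mathbb Q_p}[u]}&\text{if $K/\mathbb Q_p$ is unramified}.\end{cases}$$

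**Proposition 5.2.** *There is $c\in K^\times$ such that $\tau^\sharp(\chi)=\det_\chi(c)^{-1}\eta(\chi)$ for all $\chi\in R_G$.*

*Proof.* We choose a generator $c$ of $\pi^2\mathfrak D_K$ such that
$$\mathbf e_K(\pi x/c)=\zeta^{\operatorname{Tr}_{k_K/\mathbb F_p}\bar x}\qquad(x\in O_K).$$
If $K/\mathbb Q_p$ is unramified, take $c=p^2$. If it is ramified, then $p\in\pi^2O_K$, so the Teichmüller lifts form an additive complement to $\pi O_K/\pi^2$ in $O_K/\pi^2$. By additive duality we may then also require that $\mathbf e_K([x]/c)=1$ for all $x\in k_K$. In both cases
$$\mathbf e_{K_u}([u]/c)=\eta(\chi).$$
In the ramified case this uses the congruence $\operatorname{Tr}_{K_u/K}[u]\equiv[\operatorname{Tr}_{k_u/k_K}u]\pmod p$.

If $u=0$, then $\chi$ is linear and unramified, and $\tau^\sharp(\chi)=\chi(\pi^2\mathfrak D_K)^{-1}=\chi(c)^{-1}$.

Suppose $u\ne0$. The character $\lambda$ of $K_u^\times$ is trivial on Teichmüller units. Since $\lambda\circ N_{K'/K_u}=\chi_u$ and $K'/K_u$ is unramified, Lemma 5.1 gives
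$$\lambda(1+\pi x)=\zeta^{-\operatorname{Tr}_{k_u/\mathbb F_p}(u\bar x)}\qquad(x\in O_{K_u}).$$
Write the units modulo $\pi^2$ as $[s](1+\pi[x])$. Then (G1) gives
$$\tau_{K_u}(\lambda)=\lambda(c)^{-1}\sum_{s\in k_u^\times}\mathbf e_{K_u}([s]/c)\sum_{x\in k_u}\zeta^{\operatorname{Tr}_{k_u/\mathbb F_p}((s-u)x)}=|k_u|\,\lambda(c)^{-1}\eta(\chi).$$

The character $\kappa=\det_{\operatorname{Ind}1}$ is unramified of order at most $2$, so $\tau_K(\operatorname{Ind}1)=\kappa(c)^{-1}$. The formula for the determinant of an induced character gives $\det_\chi(c)=\kappa(c)\lambda(c)$. Finally, $y(\chi)=1$ and $q^{\operatorname{sw}(\chi)}=|k_u|$. The result now follows from (G2). ∎

### 5.3. The norm resolvent

**Proposition 5.3.** *We have $\mathcal N(\mathcal B)\sim_p\eta$.*

*Proof.* Put $b=b(\theta)$. By Proposition 4.2, $b$ lies in $\mathcal B=\theta^{Q-1}O_L$, it is fixed by $\phi$, and $r_P(b)=r_\theta$. Its trace to $K'$ is $\chi_0(r_\theta)=1$.

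Write $b=\mu b'$, where $b'$ is a free generator of $\mathcal B$ over the local ring $O_{K'}[P]$. The trace of $b'$ lies in $\mathcal B\cap K'=O_{K'}$. Taking traces therefore shows that the augmentation of $\mu$ is a unit. So $\mu$ is a unit, and $b$ is also a generator. By (R4),
$$\mathcal N(\mathcal B)\sim_p\operatorname{Det}(\nu),\qquad\nu=\prod_{\sigma\in\Omega_{\mathbb Q_p}/\Omega_K}\sigma r_\theta,$$
for any choice of representatives. Write $q=p^f$.

*Case 1: $K/\mathbb Q_p$ is ramified.* Let $\sigma_1,\dots,\sigma_n$ represent $\mathcal I_p/(\mathcal I_p\cap\Omega_K)$, and put
$$\nu_0=\prod_i\sigma_ir_\theta=\prod_ir_{\sigma_i\theta}.$$
The $\sigma_i$ also represent $\Omega_E/\Omega_{K'}$, where $E=\mathbb Q_p(\mu_{Q-1})$ is the maximal unramified subfield of $K'$. So an element $\omega\in\mathcal I_p$ multiplies $\nu_0$ by the image in $P$ of the transfer of $\omega$ from $\Omega_E^{ab}$ to $\Omega_{K'}^{ab}$.

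By class field theory, this transfer lies in $\operatorname{rec}_{K'}(O_E^\times)$. Since $\pi^2$ divides $p$, we have $O_E^\times\subseteq\mu_{Q-1}(1+\pi^2O_{K'})$. By Lemma 5.1 the transfer acts trivially on $L$. Hence $\nu_0\in\mathbb Q_p^{ur}[P]$.

By Proposition 4.2(3), the coefficients of $\nu_0^{\pm1}$ have valuation greater than $-1$. They lie in $\mathbb Q_p^{ur}$, so they are integral. Thus $\nu_0\in O_p^{ur}[P]^\times$.

Let $\varphi\in\Omega_{\mathbb Q_p}$ be a lift of Frobenius. With the representatives $\varphi^j\sigma_i$ for $0\le j<f$, we get $\nu=\prod_j\varphi^j\nu_0\in O_p^{ur}[P]^\times$. So $\operatorname{Det}(\nu)\sim_p1=\eta$.

*Case 2: $K/\mathbb Q_p$ is unramified.* Now $\pi\in\mathbb Q_p$, and $\mathbb Q_p(\theta)/\mathbb Q_p$ is totally ramified. Choose a lift of Frobenius $\varphi\in\Omega_{\mathbb Q_p}$ that fixes $\theta$, and use the representatives $\varphi^j$ for $0\le j<f$. Since $\varphi\theta_w=\theta_{w^p}$,
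$$\chi_u(\varphi^jr_\theta)=\sum_wb(\theta_{w^{p^j}})\,\zeta^{-\operatorname{tr}(uw)}=\rho_\theta(u^{p^j}).$$
Let $\chi=\operatorname{Ind}_{G_u}^G\lambda$ and $m=[K_u:\mathbb Q_p]$. The description of $\chi|_P$, identity (4.1) and Lemma 4.3 give
$$\operatorname{Det}(\nu)(\chi)=\prod_{i=0}^{m-1}\rho_\theta(u^{p^i})=\rho_\theta(1)^{\operatorname{Tr}_{K_u/\mathbb Q_p}[u]}=\eta(\chi).\qquad∎$$

### 5.4. Conclusion

The function $\chi\mapsto\det_\chi(c)$ lies in $\operatorname{Det}(G)$. So Propositions 5.2 and 5.3 give $\mathcal N(\mathcal B)\sim_p\tau^\sharp$.

Let $\ell\ne p$. The characters $\chi_u$ identify $O_\ell^{ur}[P]$ with a product of copies of $O_\ell^{ur}$. Choose one $u$ in each orbit of $u\mapsto u^q$. Take the unit whose component at each chosen $u$ is the corresponding value of $\eta$, and whose other components are $1$. Its determinant on $R_G$ is $\eta$. Thus $\tau^\sharp\sim_\ell1$.

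Also $y\sim_\ell1$ by (D1), because $\mathbb Z_\ell[G/I]$ is projective. With Lemma 3.1(2) we obtain $\tau'=\tau^\sharp\,y\,q^{\operatorname{sw}}\sim_\ell1$. This proves Theorem 3.2 whenever $I=P$.

## 6. Proof of Theorem 3.2 in general

Let $H\subseteq G$ be nilpotent, and put $M=L^H$. The extension $L/M$ is weakly ramified. Its inertia group $H_0$ is nilpotent, so it is the direct product of $H_1$ and a complement. By (3.1), one of these two factors is trivial. So $L/M$ is tame or satisfies $H_0=H_1$, and Theorem 3.2 holds for $L/M$. By Lemma 2.1, it remains to compare the statements for $L/K$ and $L/M$.

Put $\tau_0=\tau_K(\operatorname{Ind}_H^G1)$. By (G3), $\tau_0^2=\pm q_M^{d_{M/K}}$. By (G4), $\tau_0\in\mathbb Q(\mu_{p^\infty})$. So for $\ell\ne p$, $\tau_0$ is a unit of $O_\ell^{ur}$, and
$$\tau'_K\circ\operatorname{Ind}=\tau_0^{\deg}\,\tau'_M\sim_\ell1.$$
This proves the assertion at $\ell\ne p$.

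For the assertion at $p$, let $e_{M/K}$ be the ramification index of $M/K$, and put $s=d_{M/K}-e_{M/K}+1$. Transitivity of the different gives $|P|-|H_1|=s|H_0|$. Hence
$$\mathcal B_{L/K}=\pi_M^{-s}\,\mathcal B_{L/M}.$$
The induction formula for conductors gives
$$q_K^{\operatorname{sw}(\operatorname{Ind}\chi)}=q_M^{\operatorname{sw}(\chi)+s\chi(1)}.$$
Put $\Theta_K=\mathcal N_{L/K}(\mathcal B_{L/K})/\tau_K^\sharp$, and define $\Theta_M$ in the same way. By (R3) and (G2),
$$\Theta_K\circ\operatorname{Ind}\ \sim_p\ c^{\deg}\,\Theta_M,\qquad c=\Bigl(\frac{q_M}{N_{M/\mathbb Q_p}\pi_M}\Bigr)^{s}\,\frac{\delta_{M/K}}{\tau_0}.$$
Both factors of $c$ are units.

The wild inertia group of $\mathbb Q_p$ fixes $\Theta_K$ and $\Theta_M$ by (R1), and it fixes every element of $\operatorname{Det}(O_p^t[H]^\times)$. Evaluating at the trivial character of $H$ shows that it fixes $c$. So $c\in(O_p^t)^\times$, and $c^{\deg}=\operatorname{Det}(c)\sim_p1$. Therefore $\Theta_K\circ\operatorname{Ind}\sim_p1$, and Lemma 2.1 completes the proof. ∎

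## 7. The local square root of the inverse different

Assume that $e$ is odd, so that $\mathcal A$ exists. We begin with the tame case, which goes back to [E] for odd $|G|$ and to [ABCK] in general. We include a proof.

**Lemma 7.1.** *Let $L/K$ be tame, and put $J_{L/K}=\tau'\circ(\psi_2-2)$. Then $J_{L/K}$ is fixed by $\Omega_{\mathbb Q}$, and $J_{L/K}\sim_\ell1$ for $\ell\ne p$. Moreover $\mathcal N(\mathcal A)\sim_pJ_{L/K}\,\mathcal N(O_L)$.*

*Proof.* The first assertion follows from (G4) and $\det_{\psi_2\chi}=\det_\chi^2$. The second follows from (T) and (D3), since $\mathcal I_\ell$ fixes $\tau'$ by (G4).

For the third, (R2) allows us to enlarge $L$ by an unramified extension. So we may assume that $L=K'(\varpi)$, where $\varpi^e=\pi$ and $K'/K$ is unramified. Then (R4) applies to the generators
$$b_0=\frac1e\sum_{0\le i<e}\varpi^i\ \text{ of }O_L,\qquad a_0=\frac1e\sum_{|i|<e/2}\varpi^i\ \text{ of }\mathcal A.$$

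Let $\lambda(g)=g\varpi/\varpi$ for $g\in I$. Then $\lambda^i(r_I(b_0))=\varpi^i$ for $0\le i<e$, and $\lambda^i(r_I(a_0))=\varpi^i$ for $|i|<e/2$. Hence
$$\operatorname{Det}r_I(a_0)=\operatorname{Det}r_I(b_0)\circ(\psi_2-1)$$
on $R_I$. The operator $\psi_2$ commutes with restriction and with the Galois action. So, putting $n=\prod_\sigma\operatorname{Det}(\sigma r_I(b_0))$, we get $\mathcal N(\mathcal A)\sim_pn\circ(\psi_2-1)$ on $R_G$.

By (T), (R1) and (R4), the function $n/\tau'$ is $\sim_p1$ and is fixed by $\mathcal I_p$. So (D3) gives
$$\mathcal N(\mathcal A)\sim_p\tau'\circ(\psi_2-1)=J_{L/K}\,\tau'\sim_pJ_{L/K}\,\mathcal N(O_L).\qquad∎$$

Now let $L/K$ be weakly ramified. If $e=1$, put $j_{L/K}=1$. If $e>1$, put $H=N_G(C)$. An element of $H\cap P$ centralises $C$, so it is trivial by (3.1). Thus $G=P\rtimes H$, and $H\cong\operatorname{Gal}(L^P/K)$. Define
$$j_{L/K}(\chi)=J_{L^P/K}(\chi|_H).$$

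**Proposition 7.2.** *The function $j_{L/K}$ is fixed by $\Omega_{\mathbb Q}$, and $j_{L/K}\sim_\ell1$ for $\ell\ne p$. Moreover $\mathcal N(\mathcal A)\sim_pj_{L/K}\,\mathcal N(\mathcal B)$.*

*Proof.* If $e=1$, then $\mathcal A=\mathcal B$ and there is nothing to prove. Suppose $e>1$. The first two assertions follow from Lemma 7.1.

Let $a$ and $b$ generate $\mathcal A$ and $\mathcal B$, and write $b=\mu a$ with $\mu\in O_K[G]$. Let $\mu_0\in O_K[H]$ be the image of $\mu$ under the projection $G\to H$. The traces of $a$ and $b$ to $L^P$ generate $\mathcal A^P=\mathcal A_{L^P/K}$ and $\mathcal B^P=O_{L^P}$, and the second trace is $\mu_0$ times the first. Consider the modules
$$O_K[G]/O_K[G]\mu\cong\mathcal A/\mathcal B,\qquad O_K[G]/O_K[G]\mu_0\cong\operatorname{Ind}_H^G(\mathcal A_{L^P/K}/O_{L^P}).$$

Both are killed by $\pi$ and are cohomologically trivial, so both are projective $k_K[G]$-modules. They have the same $P$-coinvariants. Since $P$ is a normal $p$-subgroup, they have the same largest semisimple quotient. Hence they are isomorphic.

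The localisation sequence of $K$-theory now gives $\operatorname{Det}\mu\equiv\operatorname{Det}\mu_0$ modulo $\operatorname{Det}(O_K[G]^\times)$. Taking the product over $\sigma\in\Omega_{\mathbb Q_p}/\Omega_K$, we obtain
$$\frac{\mathcal N(\mathcal A)}{\mathcal N(\mathcal B)}\ \sim_p\ \frac{\mathcal N(\mathcal A_{L^P/K})}{\mathcal N(O_{L^P})}\circ\operatorname{Res}^G_H.$$
Lemma 7.1 finishes the proof. ∎

For Theorem B we need a second formula. It extends the local relation of [PV, Theorem 2], modulo determinants, to all weakly ramified extensions of odd degree.

**Proposition 7.3.** *If $|G|$ is odd, then $\mathcal N(\mathcal A)\sim_p(\tau'/y)\circ(\psi_2-1)$.*

*Proof.* Choose $\omega\in\Omega_{\mathbb Q}$ that squares all roots of unity of odd order. Then $\psi_2\chi=\omega\chi$ for characters of $G$ and of its subgroups. So $\psi_2$ preserves $\operatorname{sw}$ and commutes with induction. In particular, the right side equals $\tau^\sharp\circ(\psi_2-1)$.

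If $L/K$ is tame, the claim follows from Lemma 7.1 and (T), together with (D3) applied to $y\sim_p1$. We may therefore assume that $L/K$ is wild, so that $p$ is odd.

Suppose $I=P$. By Proposition 5.2, the values of $\tau^\sharp$ are roots of unity of odd order. So (G4) gives
$$\tau^\sharp(\chi)^2=({}^\omega\tau^\sharp)(\psi_2\chi)=\tau^\sharp(\psi_2\chi)\,{\det}_\chi(4)^{-1}.$$
Hence $\tau^\sharp\circ(\psi_2-1)\sim_p\tau^\sharp$. Since $\mathcal A=\mathcal B$, the claim follows from Theorem 3.2.

In general, let $H$ be a nilpotent subgroup and put $M=L^H$. As in §6, $L/M$ falls under one of the two cases just treated. The exponent $d_{M/K}$ is even, and $\mathcal A_{L/K}=\pi_M^{-d_{M/K}/2}\mathcal A_{L/M}$. The square of the constant in (R3) therefore lies in $\mathbb Z_p^\times$. Since $p$ is odd, that constant is a unit of $O_p^{ur}$. Thus
$$\mathcal N_{L/K}(\mathcal A_{L/K})\circ\operatorname{Ind}\sim_p\mathcal N_{L/M}(\mathcal A_{L/M}).$$
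The right side of the claimed formula commutes with induction by (G2), because $\psi_2\chi-\chi$ has degree zero. Apply Lemma 2.1. ∎

## 8. Proofs of the global theorems

Let $N/F$ be weakly ramified with group $G$. For each finite place $v$ of $F$, fix a completion $N_v/F_v$. We regard its character functions $\tau_v,y_v,z_v,j_v,\mathcal N_v,\dots$ as functions on $R_G$, by restricting characters to the decomposition group.

Let $S$ be the set of places of $F$ dividing the absolute discriminant of $N$. For $v\notin S$ above $p$, we have $\tau_v=j_v=1$ and $\mathcal N_v\sim_p1$.

### 8.1. Fröhlich's representative

We use Fröhlich's Hom-description [F, I §2]. Put $\mathcal H_\ell=\operatorname{Hom}_{\Omega_{\mathbb Q_\ell}}(R_G,\mathbb Q_\ell^{c\times})$ for $\ell\le\infty$. Then $\mathrm{Cl}(\mathbb Z[G])$ is the quotient of the restricted product of the $\mathcal H_\ell$ by the following subgroups:

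* the $\Omega_{\mathbb Q}$-fixed functions $R_G\to\mathbb Q^{c\times}$, embedded diagonally;
* the product of the groups $\operatorname{Det}(\mathbb Z_\ell[G]^\times)$ for finite $\ell$;
* the elements of $\mathcal H_\infty$ that are positive on all irreducible symplectic characters.

Let $s$ be a function with nonzero real values on the irreducible symplectic characters. Extend it by $1$ to the other irreducible characters, and write $\langle s\rangle$ for the class of the resulting element of $\mathcal H_\infty$. This class depends only on the signs of $s$, and $2\langle s\rangle=0$. The two classes in Theorem C are
$$W_{N/F}=\langle W\rangle\qquad\text{and}\qquad\langle j\rangle=\Bigl\langle\prod_{v\in S}j_v\Bigr\rangle,$$
where $W(\chi)$ is the Artin root number.

The next lemma is Fröhlich's standard description of the class of an ideal. We recall the proof to show that it does not use tameness.

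**Lemma 8.1.** *Let $\mathcal X$ be $\mathcal B_{N/F}$ or $\mathcal A_{N/F}$. Then $[\mathcal X]$ has a representative $(f_\ell)_{\ell\le\infty}$ such that*
$$f_\ell\ \sim_\ell\ \prod_{v\in S,\ v\mid\ell}\mathcal N_v(\mathcal X)\cdot\prod_{v\in S}\tau_v^{-1}\qquad(\ell<\infty),$$
*and such that $f_\infty(\chi)$ has sign $W(\chi)$ for every symplectic $\chi$.*

*Proof.* Consider the analogue of (2.1) for the set $\Sigma$ of embeddings $N\to\mathbb Q^c$, and fix a $\mathbb Z[G]$-basis of $\operatorname{Map}(\Sigma,\mathbb Z)$ given by orbit representatives. Let $\mathcal R$, $\mathcal R_\ell$ and $\mathcal R_\infty$ be the determinants of this map with respect to a $\mathbb Q[G]$-basis of $N$, a $\mathbb Z_\ell[G]$-basis of $\mathbb Z_\ell\otimes\mathcal X$, and an $\mathbb R[G]$-basis of $\mathbb R\otimes N$. By definition, $[\mathcal X]$ is represented by $(\mathcal R_\ell/\mathcal R)_\ell$.

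Let $\mathcal T(\chi)$ be the global Galois Gauss sum of $\operatorname{Ind}_F^{\mathbb Q}\chi$, that is, the product of its local Gauss sums. By (G2) and (G3),
$$\mathcal T=\mathcal T(1)^{\deg}\prod_{v\in S}\tau_v,\qquad\mathcal T(1)^2=\operatorname{disc}(F).$$
An element $\omega\in\Omega_{\mathbb Q}$ multiplies both $\mathcal R$ and $\mathcal T$ by the function $\chi\mapsto\det_{\operatorname{Ind}\chi}(\omega)$. For $\mathcal R$ this comes from the permutation of $\Sigma$, and for $\mathcal T$ it is (G4). So $\mathcal R/\mathcal T$ is fixed by $\Omega_{\mathbb Q}$, and we may take $f_\ell=\mathcal R_\ell/\mathcal T$.

For finite $\ell$, decomposing according to the places above $\ell$ gives $\mathcal R_\ell\sim_\ell\prod_{v\mid\ell}\delta_{F_v}^{\deg}\mathcal N_v(\mathcal X)$. Also $\prod_{v\mid\ell}\delta_{F_v}\in\mathcal T(1)\,\mathbb Z_\ell^\times$. This proves the first assertion.

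Let $\chi$ be symplectic, and let $n^-$ be the dimension of the $(-1)$-eigenspace of complex conjugation on $\operatorname{Ind}_F^{\mathbb Q}\chi$. It is even. At a real place of $F$, use the generator $1$ if the place stays real, and $(1+i)/2$ if it does not. At a complex place use the basis $1,i$. Then $\mathcal R_\infty(\chi)\in i^{n^-}\mathbb R_{>0}$. The formula for the root number in terms of the Gauss sum [M] gives $\mathcal T(\chi)\in W(\chi)\,i^{n^-}\mathbb R_{>0}$. This proves the second assertion. ∎

### 8.2. Proof of Theorem C

For $v\in S$ above $p$, put $h_v=y_v\,z_v^{-1}\,q_v^{\operatorname{sw}_v}$. Theorem 3.2 and Lemma 3.1 give
$$\tau_v/\mathcal N_v(\mathcal B)\ \sim_p\ y_v^2\,q_v^{\operatorname{sw}_v}\ \sim_p\ h_v,\qquad\qquad\tau_v\ \sim_\ell\ y_v\ \sim_\ell\ h_v\quad(\ell\ne p).$$
By Lemma 3.1(3), the function $h=\prod_{v\in S}h_v$ is fixed by $\Omega_{\mathbb Q}$ and is positive on symplectic characters.

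Take the representative $(f_\ell)$ of $[\mathcal B_{N/F}]$ from Lemma 8.1. Then $(hf_\ell)$ represents the same class, and $hf_\ell\sim_\ell1$ for all finite $\ell$. By (D2), $hf_\ell\in\operatorname{Det}(\mathbb Z_\ell[G]^\times)$. The component $hf_\infty$ has the same signs as $W$. Hence $[\mathcal B_{N/F}]=W_{N/F}$.

Now take the representative $(f_\ell)$ of $[\mathcal A_{N/F}]$, and put $j=\prod_{v\in S}j_v$. By Proposition 7.2, $j$ is fixed by $\Omega_{\mathbb Q}$, and $hj^{-1}f_\ell\sim_\ell1$ for all finite $\ell$. The same argument gives $[\mathcal A_{N/F}]=W_{N/F}+\langle j\rangle$. ∎

### 8.3. Proof of Theorem A

A group of odd order has no irreducible symplectic characters. So Theorem C gives $[\mathcal A_{N/F}]=0$. For the same reason, $\mathbb Q[G]$ satisfies the Eichler condition. By Jacobinski's cancellation theorem [CR, (51.24)], a locally free $\mathbb Z[G]$-module with trivial class is then free. ∎

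### 8.4. Proof of Theorem B

Let $|G|$ be odd. We recall the two elements of [BBH] (see also [Ku1, §4.1]), using the identification
$$K_0(\mathbb Z[G],\mathbb Q[G])=\bigoplus_{\ell<\infty}\mathcal H_\ell/\operatorname{Det}(\mathbb Z_\ell[G]^\times).$$
The lattices $\mathcal A_{N/F}$ and $\operatorname{Map}(\Sigma,\mathbb Z)$, together with the global map (2.1), define a class in $K_0(\mathbb Z[G],\mathbb Q^c[G])$. The element $\mathfrak a_{N/F}$ is this class minus the class of the twisted Gauss sum $\mathcal T(1)^{\deg}\prod_{v\in S}\tau_v'\circ(\psi_2-1)$. The element $\mathfrak c_{N/F}$ is the idelic twisted unramified characteristic. Their $\ell$-components are represented by
$$\mathfrak a_\ell=\mathcal R_\ell\cdot\mathcal T(1)^{-\deg}\prod_{v\in S}\tau'_v\circ(1-\psi_2),\qquad\mathfrak c_\ell=\prod_{v\in S,\ v\mid\ell}y_v\circ(1-\psi_2),$$
where $\mathcal R_\ell$ is formed with $\mathcal X=\mathcal A_{N/F}$. Both functions lie in $\mathcal H_\ell$, because $\mathcal R_\ell/\mathcal T$ does, and because $y_v$ and $\tau_v\circ(\psi_2-2)$ are fixed by $\Omega_{\mathbb Q}$.

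If $v\nmid\ell$, then $\tau_v'$ is fixed by $\mathcal I_\ell$. So Theorem 3.2 and (D3) give $\tau'_v\circ(1-\psi_2)\sim_\ell1$. The proof of Lemma 8.1 and Proposition 7.3 now give
$$\mathfrak a_\ell\ \sim_\ell\prod_{v\in S,\ v\mid\ell}\mathcal N_v(\mathcal A)\cdot\bigl(\tau'_v\circ(1-\psi_2)\bigr)\ \sim_\ell\prod_{v\in S,\ v\mid\ell}y_v\circ(1-\psi_2)=\mathfrak c_\ell.$$
By (D2), $\mathfrak a_\ell/\mathfrak c_\ell\in\operatorname{Det}(\mathbb Z_\ell[G]^\times)$ for every $\ell$. Hence $\mathfrak a_{N/F}=\mathfrak c_{N/F}$. ∎

## References

[ABCK] A. Agboola, D. Burns, L. Caputo, Y. Kuang, *On the square root of the inverse different*, Canad. J. Math. 76 (2024), 283–318.

[BBH] W. Bley, D. Burns, C. Hahn, *On refined metric and hermitian structures in arithmetic, I: Galois–Gauss sums and weak ramification*, Ann. K-Theory 5 (2020); arXiv:1806.02235.

[CR] C. W. Curtis, I. Reiner, *Methods of Representation Theory*, Vol. II, Wiley, 1987.

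[CT] Ph. Cassou-Noguès, M. J. Taylor, *Opérations d'Adams et groupe des classes d'algèbre de groupe*, J. Algebra 95 (1985).

[CV] L. Caputo, S. Vinatier, *Galois module structure of the square root of the inverse different in even degree tame extensions of number fields*, J. Algebra 468 (2016).

[E] B. Erez, *The Galois structure of the square root of the inverse different*, Math. Z. 208 (1991), 239–255.

[F] A. Fröhlich, *Galois Module Structure of Algebraic Integers*, Springer, 1983.

[J] H. Johnston, *Explicit integral Galois module structure of weakly ramified extensions of local fields*, Proc. Amer. Math. Soc. 143 (2015); arXiv:1204.2133.

[Kö] B. Köck, *Galois structure of Zariski cohomology for weakly ramified covers of curves*, Amer. J. Math. 126 (2004).

[Ku1] Y. Kuang, *On the Galois–Gauss sums of weakly ramified characters*, arXiv:2203.14131.

[Ku2] Y. Kuang, *On Galois–Gauss sums and the square root of the inverse different*, arXiv:2210.10347.

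[LT] J. Lubin, J. Tate, *Formal complex multiplication in local fields*, Ann. of Math. 81 (1965).

[M] J. Martinet, *Character theory and Artin L-functions*, in *Algebraic Number Fields* (A. Fröhlich, ed.), Academic Press, 1977.

[P] E. J. Pickett, *Explicit construction of self-dual integral normal bases for the square-root of the inverse different*, J. Number Theory 129 (2009); arXiv:1007.0332.

[PT] E. J. Pickett, L. Thomas, *Formal group exponentials and Galois modules in Lubin–Tate extensions*, arXiv:1201.4023.

[PV] E. J. Pickett, S. Vinatier, *Self-dual integral normal bases and Galois module structure*, Compositio Math. 149 (2013); arXiv:1007.0665.

[R] M. Raynaud, *Schémas en groupes de type $(p,\dots,p)$*, Bull. Soc. Math. France 102 (1974).

[S1] J.-P. Serre, *Local Fields*, Springer, 1979.

[S2] J.-P. Serre, *Linear Representations of Finite Groups*, Springer, 1977.

[T1] M. J. Taylor, *On Fröhlich's conjecture for rings of integers of tame extensions*, Invent. Math. 63 (1981), 41–79.

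[T2] M. J. Taylor, *Classgroups of Group Rings*, Cambridge University Press, 1984.

[V1] S. Vinatier, *Structure galoisienne dans les extensions faiblement ramifiées de $\mathbb Q$*, J. Number Theory 91 (2001).

[V2] S. Vinatier, *Sur la racine carrée de la codifférente*, J. Théor. Nombres Bordeaux 15 (2003), 393–410.
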